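\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}

\title{A proof of the Total Colouring Conjecture\\ for planar and $K_5$-minor-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{total-colouring} of a graph colours its vertices and edges so that any two of them that are adjacent or incident get different colours. The \emph{Total Colouring Conjecture} asserts that $\Delta+2$ colours suffice when the maximum degree is $\Delta$. For planar graphs, $\Delta=6$ has been the only open case since 1999. We combine the Gallai--Edmonds decomposition with Haxell's theorem on independent transversals to show that eight colours suffice for every 4-colourable graph of maximum degree~6 in which some matching covers the vertices of degree~6. With the Four Colour Theorem, this completes the proof of the Total Colouring Conjecture for planar graphs, and more generally for graphs with no $K_5$ minor.
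\end{abstract}

\section{Introduction}
\label{s:introduction}

All graphs in this paper are finite and simple. For a vertex $v$ of a graph $G$, we write $d_G(v)$ for its degree and $N_G[v]$ for its closed neighbourhood. The maximum degree is $\Delta(G)$, or just $\Delta$. For $X\subseteq V(G)$, we write $e_G(X)$ for the number of edges of the induced subgraph $G[X]$, and $\partial_G(X)$ for the set of edges with exactly one end in $X$. A vertex $v$ is \emph{interior} to $X$ if $N_G[v]\subseteq X$. A set of vertices is \emph{stable} if it induces no edge, and is a \emph{packing} if the closed neighbourhoods of its members are pairwise disjoint. A matching \emph{covers} the ends of its edges and leaves all other vertices \emph{exposed}. A graph is \emph{4-colourable} if its vertex set is the union of four stable sets.

In an \emph{edge-colouring}, edges with a common end must have different colours. Vizing~\cite{Vizing64} proved that $\Delta+1$ colours are always enough, and the graphs for which $\Delta$ colours are enough are called \emph{Class~1}.

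In a \emph{total-colouring}, both vertices and edges are coloured. Adjacent vertices must have different colours, and so must edges with a common end, and so must an edge and each of its ends. The minimum number of colours is the \emph{total chromatic number} $\chi_T(G)$. The Total Colouring Conjecture (TCC), due to Behzad~\cite{Behzad} and Vizing~\cite{Vizing68}, is the inequality $\chi_T(G)\leq\Delta(G)+2$. It was proved for $\Delta\leq3$ by Rosenfeld~\cite{Rosenfeld} and Vijayaditya~\cite{Vijayaditya}, and for $\Delta\in\{4,5\}$ by Kostochka~\cite{Kostochka4,Kostochka5}. For larger degrees, much of the work concerns classes with a useful structure. For example, Machado, de Figueiredo and Trotignon~\cite{MFT} used a decomposition theorem to finish the determination of $\chi_T$ for $\{$square,unichord$\}$-free graphs.

Planar graphs have received particular attention. Borodin~\cite{Borodin89} proved the TCC for planar graphs with $\Delta\geq9$. A well-known argument shows that a 4-colourable graph satisfies $\chi_T\leq\Delta+3$, and even $\chi_T\leq\Delta+2$ if it is Class~1 (see~\cite{BCFN,JensenToft}). With the Four Colour Theorem~\cite{AppelHaken,RSST} and Vizing's theorem that planar graphs with $\Delta\geq8$ are Class~1, this gives the case $\Delta=8$. Sanders and Zhao~\cite{SandersZhao} settled $\Delta=7$ in 1999. Yang and Wu~\cite{YangWu} later proved the TCC for all $K_5$-minor-free graphs with $\Delta\geq7$.

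This leaves $\Delta=6$, where the general bound for planar graphs has been nine colours.\footnote{A proof of the whole TCC is claimed in the preprint~\cite{Murthy}. Later papers such as~\cite{Zhu,ZhuZhouXu} still list the planar case as open, and we make no use of that claim.} Eight colours are known to suffice when certain arrangements of short cycles are forbidden; see for instance~\cite{SunWuWuHou,ZhuXu,ZhuZhouXu}. The closest result to ours is a recent theorem of Zhu~\cite{Zhu}, who proved that eight colours suffice for \emph{maximal} planar graphs with $\Delta\leq6$. As noted there, this does not cover all planar graphs, because triangulating a graph may increase its maximum degree.

We prove that every planar graph of maximum degree~6 has a total-colouring with eight colours. Thus \emph{the TCC holds for all planar graphs}. The proof needs only two properties of the graph: that it is 4-colourable, and that it has a matching covering the vertices of degree~6. It therefore applies to $K_5$-minor-free graphs as well. Table~\ref{t:status} lists the resulting bounds.

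\begin{table}[t]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Class & $\Delta\leq5$ & $\Delta=6$ & $\Delta\geq7$\\
\hline\hline
maximal planar & $\Delta+2$~\cite{Kostochka4,Kostochka5,Rosenfeld,Vijayaditya} & $\Delta+2$~\cite{Zhu} & $\Delta+2$~\cite{Borodin89,JensenToft,SandersZhao}\\
planar & $\Delta+2$~\cite{Kostochka4,Kostochka5,Rosenfeld,Vijayaditya} & $\Delta+2$~$(*)$ & $\Delta+2$~\cite{Borodin89,JensenToft,SandersZhao}\\
$K_5$-minor-free & $\Delta+2$~\cite{Kostochka4,Kostochka5,Rosenfeld,Vijayaditya} & $\Delta+2$~$(*)$ & $\Delta+2$~\cite{YangWu}\\
\hline
\end{tabular}
\caption{Upper bounds on the total chromatic number. The entries marked $(*)$ are new.}
\label{t:status}
\end{table}

The new entries are obtained without discharging. As in the argument for Class~1 graphs and in~\cite{Zhu}, we colour the vertices with four colours, spend the other colours on matchings, and reuse the first four colours on the remaining edges. The difficulty is that a matching may fail to cover a vertex whose degree needs to drop. We then give that vertex the colour of the matching, which releases one of the first four colours for an edge at that vertex. For this to work, the exposed vertices must be stable in the original graph, including the edges already removed. They must also be far enough apart for the next matching to be found. Most of the proof is devoted to meeting these two requirements together.

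Section~\ref{s:decomposing} recalls the Gallai--Edmonds decomposition, derives a version of it that controls the exposed vertices, and uses this version to find four matchings. Section~\ref{s:colouring} turns these matchings into a total-colouring.

\section{Decomposing graphs by means of matchings}
\label{s:decomposing}

\subsection{Decomposition theorem}

A graph is \emph{factor-critical} if the removal of any one vertex leaves a graph with a perfect matching. A component is \emph{odd} or \emph{even} according to its number of vertices. We use the following part of the Gallai--Edmonds structure theorem.

\begin{theorem}[Gallai and Edmonds, see {\cite[Section~3.2]{LovaszPlummer}}]
\label{t:GE}
Every graph $F$ has a set $S\subseteq V(F)$ such that:
\begin{itemize}
\item every even component of $F-S$ has a perfect matching;
\item every odd component of $F-S$ is factor-critical;
\item some matching of $F$ joins the vertices of $S$ to $|S|$ different odd components of $F-S$.
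\end{itemize}
\end{theorem}

We call such a set $S$ a \emph{Gallai--Edmonds set} of $F$. The vertex sets of the odd components of $F-S$ are its \emph{pieces}. No edge joins two pieces, and every edge leaving a piece ends in $S$.

Theorem~\ref{t:GE} leaves some freedom in the choice of the exposed vertices. We shall exploit it by means of the following theorem, stated in the form given in~\cite[Theorem~2]{GrafHaxell}.

\begin{theorem}[Haxell~\cite{Haxell95,Haxell01}]
\label{t:Haxell}
Let $Q$ be a graph whose vertex set is partitioned into non-empty stable sets $V_i$, $i\in I$. For $J\subseteq I$, put $V_J=\bigcup_{i\in J}V_i$. Suppose that $|Y|\geq2|J|-1$ whenever $J\neq\emptyset$, $Y\subseteq V_J$, and every vertex of $V_J$ (including those of $Y$) has a neighbour in $Y$. Then $Q$ has a stable set containing exactly one vertex of each $V_i$.
\end{theorem}

\subsection{Decomposition theorem with stable exposed sets}

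Let $S$ be a Gallai--Edmonds set of $F$. A \emph{weighting} gives a weight $x(e)\geq0$ to each edge $e$ between $S$ and a piece, in such a way that the weights at each vertex of $S$ add up to at most~1. For a piece $D$, we write $x(D)$ for the total weight of $\partial_F(D)$.

In the next theorem, $A_D$ is the set of vertices of $D$ that we allow to be exposed. The graph $R$ records further pairs of vertices that must not both be exposed. The statement is in the spirit of the results of Aharoni and Berger~\cite{AharoniBerger} on bases of a matroid that are stable in a graph, but we derive it directly from Theorem~\ref{t:Haxell}.

\begin{theorem}
\label{t:select}
Let $F$ and $R$ be graphs on the same vertex set, with $\Delta(R)\leq k$ and $k\geq1$. Let $S$ be a Gallai--Edmonds set of $F$ and let $x$ be a weighting. Suppose that each piece $D$ has a subset $A_D$ such that either $A_D$ contains an isolated vertex of $R$, or
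\begin{equation}
\label{e:condition}
x(D)+\frac{|A_D|}{2k}\geq1.
\end{equation}
Then $F$ has a matching whose set of exposed vertices is contained in $\bigcup_D A_D$, has at most one vertex in each piece, and is stable in $F\cup R$.
\end{theorem}

\begin{proof}
We build an auxiliary graph $Q$, whose vertices we call \emph{nodes}. It has one class of nodes $V_D=A_D\cup\partial_F(D)$ for each piece $D$, so a node is either a vertex or an edge of $F$. The classes are disjoint, and they are non-empty by hypothesis. Two nodes in different classes are adjacent if they are vertices that are adjacent in $R$, or if they are edges with the same end in $S$. There are no other adjacencies.

We check the hypothesis of Theorem~\ref{t:Haxell}. Let $J$ be a non-empty set of pieces, and let $Y\subseteq V_J$ contain a neighbour of every node of $V_J$. No node of $V_J$ is isolated in $Q$, so~\eqref{e:condition} holds for every $D\in J$. Let $S_J$ be the set of vertices of $S$ that have a neighbour in $F$ belonging to a piece of $J$. Since $x$ is a weighting, $|S_J|\geq\sum_{D\in J}x(D)$.

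For $s\in S_J$, some node of $V_J$ is an edge with end $s$. This node has a neighbour $e\in Y$, and $e$ in turn has a neighbour $e'\in Y$. So $Y$ contains two different edges $e,e'$ with end $s$. Hence at least $2|S_J|$ nodes of $Y$ are edges of $F$. Also, each vertex of $\bigcup_{D\in J}A_D$ is adjacent in $R$ to a member of $Y$, so at least $\sum_{D\in J}|A_D|/k$ nodes of $Y$ are vertices of $F$. Therefore
\[
|Y|\geq2|S_J|+\sum_{D\in J}\frac{|A_D|}{k}
\geq2\sum_{D\in J}\Bigl(x(D)+\frac{|A_D|}{2k}\Bigr)\geq2|J|.
\]

By Theorem~\ref{t:Haxell}, we can select for each piece $D$ either a vertex of $A_D$ or an edge of $\partial_F(D)$, so that the selected vertices are stable in $R$ and the selected edges have different ends in $S$.

Let $B$ be the bipartite graph with sides $S$ and the set of pieces, in which $s$ is adjacent to $D$ when $F$ has an edge from $s$ to $D$. The selected edges give a matching of $B$. Enlarge it along augmenting paths to a maximum matching $M_B$ of $B$. Augmenting never uncovers a vertex, so $M_B$ covers every piece for which an edge was selected. By Theorem~\ref{t:GE}, it also covers $S$.

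Replace each edge of $M_B$ by a corresponding edge of $F$. In each piece covered by $M_B$, exactly one vertex is now covered, and we add a perfect matching of the rest of the piece. Every other piece has a selected vertex, and we add a perfect matching of the piece minus that vertex. These matchings exist because the pieces are factor-critical. Finally, add a perfect matching of each even component of $F-S$.

Only selected vertices are exposed by the resulting matching. They are stable in $R$, and they are stable in $F$ because they lie in different pieces.
\end{proof}

\subsection{Four matchings}

We apply Theorem~\ref{t:select} four times. In Section~\ref{s:colouring}, the graph $F$ will consist of the edges that remain, and $R$ of the matchings already removed.

\begin{lemma}
\label{l:six}
Let $F$ be a graph with $\Delta(F)\leq6$ such that $e_F(X)\leq3(|X|-1)$ for every vertex set $X$ of odd size. Then some matching of $F$ covers all vertices of degree~$6$.
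\end{lemma}

\begin{proof}
Take a Gallai--Edmonds set of $F$ and the weighting with all weights $1/6$. Let $R$ have no edges, let $k=1$, and let $A_D$ be the set of vertices of the piece $D$ with degree at most~5 in $F$. If $A_D\neq\emptyset$, then it contains an isolated vertex of $R$. Otherwise $|\partial_F(D)|=6|D|-2e_F(D)\geq6$, so $x(D)\geq1$. Theorem~\ref{t:select} gives the matching.
\end{proof}

The vertices exposed by the second matching will have a larger degree than the others once that matching is removed. We prepare for this by finding a suitable neighbour for each of them.

\begin{lemma}
\label{l:five}
Let $F$ be a $5$-regular graph, and let $R$ be a graph on $V(F)$ with $\Delta(R)\leq1$. Then $F$ has a matching whose set $T$ of exposed vertices is stable in $F\cup R$ and is a packing of $F$. Moreover, the matching can be chosen so that some packing $W$ of $F$, disjoint from $T$, contains a neighbour in $F$ of every vertex of $T$.
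\end{lemma}

\begin{proof}
Take a Gallai--Edmonds set of $F$, the weighting with all weights $1/5$, and $k=1$. Let $D$ be a piece. If $|\partial_F(D)|\geq5$, then~\eqref{e:condition} holds with $A_D=\emptyset$.

If $|\partial_F(D)|\leq4$, let $A_D$ be the set of vertices interior to $D$. We have $|D|\geq6$, since $|D|\leq5$ would give $|\partial_F(D)|\geq|D|(6-|D|)\geq5$. At most four vertices of $D$ are not interior, so $|A_D|\geq2$ and~\eqref{e:condition} holds again.

Let $T$ be the set of vertices exposed by the matching of Theorem~\ref{t:select}. Each $t\in T$ is interior to a piece $D_t$ with $|\partial_F(D_t)|\leq4$, and these pieces are all different. The five neighbours of $t$ lie in $D_t$, so one of them, say $w_t$, is interior to $D_t$. Put $W=\{w_t:t\in T\}$. Since $N_F[t]\cup N_F[w_t]\subseteq D_t$ for every $t$, the sets $T$ and $W$ are disjoint packings.
\end{proof}

\begin{lemma}
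\label{l:four}
Let $F$ be a graph with disjoint packings $T$ and $W$, such that every vertex of $T$ has a neighbour in $W$. Suppose that the vertices of $T$ have degree~$5$ and that all other vertices have degree~$4$. Let $R$ be a graph on $V(F)$ with $\Delta(R)\leq2$. Then $F$ has a matching that covers $T$ and whose set of exposed vertices is stable in $F\cup R$ and is a packing of $F$.
\end{lemma}

\begin{proof}
For each $t\in T$, let $w_t$ be a neighbour of $t$ in $W$. These vertices are all different, because $T$ is a packing. Take a Gallai--Edmonds set $S$ of $F$. An edge between $S$ and a piece gets weight~0 if it is of the form $tw_t$ with $t\in T\cap S$, and weight $1/4$ otherwise. Each vertex of $S$ is incident to at most four edges of positive weight, so this is a weighting. For each piece $D$, put
\[
A_D=(D\cap W)\cup\{v\in D\setminus T: v\text{ is interior to }D\}.
\]
Let $p$ be the number of edges of positive weight in $\partial_F(D)$. With $k=2$, condition~\eqref{e:condition} reads $p+|A_D|\geq4$. We verify it in two cases.

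\medskip\noindent\textbf{Case 1:} $|\partial_F(D)|\geq4$. The edges of weight~0 in $\partial_F(D)$ have different ends in $D\cap W$. Hence $p+|A_D|\geq|\partial_F(D)|\geq4$.

\medskip\noindent\textbf{Case 2:} $|\partial_F(D)|\leq3$. A vertex of $D\setminus(T\cup A_D)$ is not interior to $D$ and is not in $W$, so it is incident to an edge of positive weight. Hence $p+|A_D|\geq|D\setminus T|$, and it is enough to show that $|D\setminus T|\geq4$. We have $|D|\geq5$, since $|D|\leq4$ would give $|\partial_F(D)|\geq|D|(5-|D|)\geq4$. So we are done if $|D\cap T|\leq1$. Otherwise take two vertices of $D\cap T$. As $T$ is a packing, they have ten different neighbours in all, none of them in $T$. At most three of these lie outside $D$, so $|D\setminus T|\geq7$.

\medskip
Theorem~\ref{t:select} now gives a matching whose exposed vertices are stable in $F\cup R$. It covers $T$, because no $A_D$ meets $T$. Let $u$ and $u'$ be two exposed vertices, lying in the different pieces $D$ and $D'$. If both are in $W$, then $N_F[u]\cap N_F[u']=\emptyset$ because $W$ is a packing. Otherwise we may assume that $u$ is interior to $D$. Then $N_F[u]\subseteq D$ and $N_F[u']\subseteq D'\cup S$, and these sets are again disjoint.
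\end{proof}

For the last matching, condition~\eqref{e:condition} may fail at some pieces. We show that these have only five vertices. They will be coloured separately.

\begin{lemma}
\label{l:three}
Let $F$ be a graph and let $T$ be the union of two packings of $F$. Suppose that the vertices of $T$ have degree~$4$ and that all other vertices have degree~$3$. Let $R$ be a graph on $V(F)$ with $\Delta(R)\leq3$. Then there are a matching $M$ of $F$ covering $T$ and a family $\mathcal E$ of disjoint vertex sets such that:
\begin{itemize}
\item each $D\in\mathcal E$ satisfies $|D|=5$, $e_F(D)=8$ and $|\partial_F(D)|\leq1$;
\item the vertices that are exposed by $M$ and lie in no member of $\mathcal E$ form a stable set of $F\cup R$.
\end{itemize}
\end{lemma}

\begin{proof}
A closed neighbourhood contains at most one vertex of any packing, and so at most two vertices of $T$. Thus a vertex of $T$ has at most one neighbour in $T$, and any other vertex has at most two.

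Take a Gallai--Edmonds set $S$ of $F$. Give weight $1/d_F(s)$ to each edge from a vertex $s\in S$ to a piece. This is a weighting, and every weight is at least $1/4$. Let $k=3$, and put $A_D=D\setminus T$ for every piece $D$.

Suppose first that $D=\{v\}$. If $v\in T$, then four edges leave $D$, so $x(D)\geq1$. If $v\notin T$, then some neighbour of $v$ has degree~3, so
\[
x(D)+\frac{|A_D|}{6}\geq\frac14+\frac14+\frac13+\frac16=1.
\]
Hence~\eqref{e:condition} holds for pieces with one vertex.

Now suppose that $|D|\geq3$, and put $a=|D\setminus T|$, $b=|\partial_F(D)|$ and $t=|D\cap T|$. Adding the degrees of the vertices of $D$ gives
\begin{equation}
\label{e:count}
a+b=4|D|-2e_F(D).
\end{equation}
In particular, $a+b$ is even. If $a+b\geq6$, then $x(D)+|A_D|/6\geq b/4+a/6\geq1$, so~\eqref{e:condition} holds. Let $\mathcal E$ be the family of the remaining pieces, those with $|D|\geq3$ and $a+b\leq4$.

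Let $D\in\mathcal E$. If $|D|=3$, then~\eqref{e:count} gives $a+b\geq6$. So $|D|\geq5$, because $|D|$ is odd. We count the edges between $D\cap T$ and $D\setminus T$. Each vertex of $D\cap T$ has at least three neighbours outside $T$, so there are at least $3t-b$ such edges. Each vertex of $D\setminus T$ is incident to at most two of them. Hence $3t\leq2a+b\leq8$, and $t\leq2$. It follows that $|D|=a+t\leq6$, so $|D|=5$ and $a\geq3$. Thus $a+b=4$ and $b\leq1$, and~\eqref{e:count} gives $e_F(D)=8$.

Let $R'$ be obtained from $R$ by deleting every edge with an end in a member of $\mathcal E$. For $D\in\mathcal E$, the set $A_D$ is non-empty and consists of isolated vertices of $R'$. All other pieces satisfy~\eqref{e:condition}. Theorem~\ref{t:select}, applied to $F$ and $R'$, gives a matching $M$ that covers $T$ and whose exposed vertices are stable in $F\cup R'$. Since $R$ and $R'$ induce the same graph on the vertices outside the members of $\mathcal E$, this proves the lemma.
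\end{proof}

\section{Total-colouring planar and $K_5$-minor-free graphs}
\label{s:colouring}

We now come to the main result.

\begin{theorem}
\label{t:main}
Every planar graph $G$ satisfies $\chi_T(G)\leq\Delta(G)+2$. The same holds for every $K_5$-minor-free graph.
\end{theorem}

The case $\Delta=6$ will follow from a statement that does not involve planarity.

\begin{theorem}
\label{t:eight}
Let $G$ be a $4$-colourable graph with $\Delta(G)\leq6$. If some matching of $G$ covers all vertices of degree~$6$, then $\chi_T(G)\leq8$.
\end{theorem}

Two extension lemmas take care of the edges left over by the matchings of Section~\ref{s:decomposing}. The first is known. Edwards, Gir\~ao, van den Heuvel, Kang, Puleo and Sereni~\cite{EGHKPS} proved that, in a graph of maximum degree at most~3, any precolouring of a matching with colours from $\{1,2,3,4\}$ extends to an edge-colouring with these colours. Lemma~\ref{l:subcubic} follows by attaching a pendant edge of colour $c(v)$ to each $v\in P$. We include a short proof which, like theirs, uses degree-choosability.

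\begin{lemma}
\label{l:subcubic}
Let $H$ be a graph with $\Delta(H)\leq3$, let $P$ be a set of vertices of degree at most~$2$, and let $c:P\to\{1,2,3,4\}$ be a proper vertex-colouring of $H[P]$. Then $H$ has an edge-colouring with colours $1,2,3,4$ in which no edge incident to a vertex $v\in P$ has colour $c(v)$.
\end{lemma}

\begin{proof}
We use the theorem of Borodin~\cite{Borodin77} and of Erd\H{o}s, Rubin and Taylor~\cite{ERT}. Suppose that every vertex of a connected graph has a list of at least as many colours as its degree. The theorem says that the graph can be properly coloured from the lists if some list is larger than the degree of its vertex, or if some block is neither a complete graph nor an odd cycle. We also use the elementary fact that a cycle can be coloured from lists of size~2 unless it is odd and all lists are equal.

We may assume that $H$ is connected and has an edge. Put $\varepsilon(v)=1$ for $v\in P$ and $\varepsilon(v)=0$ otherwise, so that $d_H(v)+\varepsilon(v)\leq3$. The list of colours allowed on an edge $uv$ has size at least
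\[
4-\varepsilon(u)-\varepsilon(v)\geq d_H(u)+d_H(v)-2,
\]
and the right-hand side is the degree of $uv$ in the line graph of $H$. If the inequality is strict for some edge, we are done. So we may assume that the vertices of $P$ have degree~2 and all others have degree~3.

If $H$ is a cycle, then $P=V(H)$ and all lists have size~2. If they are all equal, then $c$ uses only two colours, so the cycle is even. In either case the edges can be coloured.

Otherwise take any cycle $C$ of $H$. As $H$ is connected and $H\neq C$, some vertex of $C$ is incident to an edge $e\notin E(C)$. The edges of $C$ and the edge $e$ lie in one block of the line graph. This block has at least four vertices and contains a triangle, so it is not a cycle. It is not complete either, since four pairwise adjacent edges of $H$ would have a common end. The theorem applies.
\end{proof}

The second lemma deals with the sets of five vertices that arise in Lemma~\ref{l:three}.

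\begin{lemma}
\label{l:small}
Let $K$ be a graph with five vertices and eight edges. Suppose that at each vertex $v$, at most $4-d_K(v)$ of the colours $1,\dots,5$ are forbidden. Then $K$ has an edge-colouring with colours $1,\dots,5$ in which no edge has a colour forbidden at one of its ends.
\end{lemma}

\begin{proof}
We may assume that exactly $4-d_K(v)$ colours are forbidden at each $v$. The graph $K$ is obtained from $K_5$ by deleting two edges.

\medskip\noindent\textbf{Case 1:} the deleted edges have a common end. Call them $ya$ and $yb$, and let $u,v$ be the other two vertices. Two colours are forbidden at $y$, one at each of $a,b$, and none at $u,v$. Give both $uv$ and $ab$ a colour $\gamma$ that is forbidden at neither $a$ nor $b$. At least two colours other than $\gamma$ are allowed at $y$; give one to $yu$ and another to $yv$. The remaining edges form the cycle $uavbu$, and each of them still has at least two colours available. This cycle is even, so it can be coloured.

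\medskip\noindent\textbf{Case 2:} the deleted edges are disjoint. Then $K$ consists of a cycle $r_1r_2r_3r_4r_1$ and a vertex $h$ adjacent to every $r_i$. One colour $f_i$ is forbidden at $r_i$, and none at $h$. If all $f_i$ are equal, say to~5, then give colour $i$ to $hr_i$ and colour $i+2$ to $r_ir_{i+1}$, where indices and colours are read modulo~4 in $\{1,2,3,4\}$.

Otherwise, by renaming vertices and colours, we may assume that $f_1=1$, $f_2=2$ and $f_3,f_4\neq5$. Give colour~5 to $r_2r_3$ and $r_4r_1$. The other six edges will get colours from $\{1,2,3,4\}$. Exchanging the names of colours 3 and 4 if necessary, assume that $f_3\neq3$, and give colour~3 to $hr_3$ and $r_1r_2$. Next colour $r_3r_4$, avoiding $3,f_3,f_4$. Then colour $hr_4$, avoiding $3$, $f_4$ and the colour of $r_3r_4$. Finally, give the pair $(hr_1,hr_2)$ the colours $(2,4)$, $(4,1)$ or $(2,1)$, according as $hr_4$ has colour $1$, $2$ or $4$.
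\end{proof}

\subsection*{Proof of Theorem~\ref{t:eight}}

\begin{proof}
Let $M_8$ be a matching of $G$ covering the vertices of degree~6, and put $F_5=G-M_8$, so that $\Delta(F_5)\leq5$. Let $c:V(G)\to\{1,2,3,4\}$ be a proper vertex-colouring of $G$.

We may assume that $F_5$ is 5-regular. If it is not, take two disjoint copies of $G$, each with its copy of $M_8$, and join the two copies of every vertex $v$ with $d_{F_5}(v)<5$ by a new edge. The new graph is 4-colourable: use $c$ on one copy and a cyclic shift of $c$ on the other. After deletion of the two copies of $M_8$, its maximum degree is at most~5 and its minimum degree exceeds that of $F_5$. After at most five such steps we obtain a supergraph of $G$ of the required kind, and it is enough to total-colour this supergraph.

We now choose matchings $M_i$ and vertex sets $T_i$ for $i=7,6,5$. The index $i$ is the colour they are meant to receive.

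Apply Lemma~\ref{l:five} to $F_5$, with $E(R)=M_8$. We obtain a matching $M_7$, its set $T_7$ of exposed vertices, and a packing $W$. Since $F_5\cup R=G$, the set $T_7$ is stable in $G$. Put $F_4=F_5-M_7$. In $F_4$, the vertices of $T_7$ have degree~5 and all others have degree~4. Deleting edges preserves packings, so $T_7$ and $W$ are disjoint packings of $F_4$. No edge at $T_7$ has been deleted, so every vertex of $T_7$ still has a neighbour in $W$.

Apply Lemma~\ref{l:four} to $F_4$, with $T=T_7$ and $E(R)=M_8\cup M_7$. We obtain a matching $M_6$ whose set $T_6$ of exposed vertices is stable in $G$, is disjoint from $T_7$, and is a packing of $F_4$. Put $F_3=F_4-M_6$. In $F_3$, both $T_7$ and $T_6$ are packings, their vertices have degree~4, and all other vertices have degree~3.

Apply Lemma~\ref{l:three} to $F_3$, with $T=T_7\cup T_6$ and $E(R)=M_8\cup M_7\cup M_6$. We obtain a matching $M$ and a family $\mathcal E$. Let $E_0$ be the set of edges of the graphs $F_3[D]$, $D\in\mathcal E$, and put $M_5=M\setminus E_0$. Let $T_5$ be the set of vertices that are exposed by $M$ and lie in no member of $\mathcal E$. Then $T_5$ is stable in $G$ and disjoint from $T_7\cup T_6$.

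Give colour~8 to the edges of $M_8$. For $i=5,6,7$, give colour $i$ to the edges of $M_i$ and to the vertices of $T_i$. Give colour $c(v)$ to each vertex $v$ of
\[
P=V(G)\setminus(T_5\cup T_6\cup T_7).
\]
There is no conflict so far, because each $T_i$ is stable in $G$ and is exposed by $M_i$. The uncoloured edges are those of $E_0$ and those of the graph $H=F_3-(M\cup E_0)$.

We check the degrees in $H$. A vertex in some $D\in\mathcal E$ has degree at most~1, because $|\partial_{F_3}(D)|\leq1$. Let $v$ be any other vertex. If $v\in T_6\cup T_7$, then $v$ has degree~4 in $F_3$ and is covered by $M$, so $d_H(v)=3$. If $v\in T_5$, then $d_H(v)=3$ as well. If $v\in P$, then $v$ has degree~3 in $F_3$ and is covered by $M$, so $d_H(v)=2$. Hence Lemma~\ref{l:subcubic} applies to $H$, $P$ and $c$, and colours the edges of $H$ with $1,2,3,4$ without conflict.

It remains to colour the edges of $K=F_3[D]$ for each $D\in\mathcal E$. At each $v\in D$, forbid those colours in $\{1,\dots,5\}$ that appear on $v$ or on a coloured edge at $v$. The edges outside $F_3$ have colours $6,7,8$, so they forbid nothing. If $v\in T_6\cup T_7$, then its own colour is 6 or 7, and at most $d_{F_3}(v)-d_K(v)=4-d_K(v)$ colours are forbidden. Otherwise at most $1+d_{F_3}(v)-d_K(v)=4-d_K(v)$ colours are forbidden. So Lemma~\ref{l:small} colours the edges of $K$. The members of $\mathcal E$ are disjoint, so these extensions do not interfere with one another. This completes a total-colouring of $G$ with eight colours.
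\end{proof}

\subsection*{Proof of Theorem~\ref{t:main}}

\begin{proof}
The bound $\chi_T\leq\Delta+2$ holds for all graphs with $\Delta\leq5$~\cite{Kostochka4,Kostochka5,Rosenfeld,Vijayaditya}. For $\Delta\geq7$, it holds for planar graphs~\cite{Borodin89,JensenToft,SandersZhao} and for $K_5$-minor-free graphs~\cite{YangWu}. So let $\Delta(G)=6$.

If $G$ is planar, then it is 4-colourable by the Four Colour Theorem~\cite{AppelHaken,RSST}, and Euler's formula gives $e_G(X)\leq3|X|-6$ whenever $|X|\geq3$. By Wagner's theorem~\cite{Wagner}, both facts extend to $K_5$-minor-free graphs (see~\cite[Section~7.3]{Diestel}). In either case, $e_G(X)\leq3(|X|-1)$ for every vertex set $X$ of odd size. By Lemma~\ref{l:six}, some matching of $G$ covers all vertices of degree~6. Theorem~\ref{t:eight} now gives $\chi_T(G)\leq8$.
\end{proof}

\end{document}
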